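\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\chr}{char}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Tsen's Theorem for Affinoid Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the field of meromorphic functions on an affinoid curve over an algebraically closed non-archimedean field. We show that every smooth projective separably rationally connected variety over $K$ has a rational point. It follows that in characteristic zero $K$ is a $C_1$ field, whatever the residue characteristic. For instance, the fraction field of $\mathbb C_p\langle T\rangle$ is $C_1$.
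\end{abstract}

\maketitle

\section{Introduction}

This note extends the theorems of Tsen and of Graber--Harris--Starr from algebraic curves to affinoid curves. A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero.

\begin{theorem}\label{main}
Let $F$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value. Let $A$ be an $F$-affinoid domain of dimension one, and let $K=\Frac A$.
\begin{enumerate}
\item Every smooth projective separably rationally connected $K$-variety has a $K$-point.
\item If $\chr F=0$, then $K$ is $C_1$.
\item For every $d$ there is a number $p_0(d)$, independent of $F$ and $A$, such that if $\chr F>p_0(d)$, then every form of degree $d$ in more than $d$ variables over $K$ has a nontrivial zero.
\end{enumerate}
\end{theorem}

The residue characteristic is arbitrary, and the forms in (2) and (3) may be singular. For the function field of an algebraic curve, (2) is Tsen's theorem, and (1) is due to Graber, Harris and Starr \cite{GHS} in characteristic zero and to de Jong and Starr \cite{dJS} in general. Tsen's count of coefficients does not apply to $K$, since the coefficients of a form may be algebraically independent over $F$.

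Whether fields of power series satisfy the same bounds as function fields is a question that goes back to Lang \cite{Lang}. The results known to us concern special forms. Choi, Dai, Lam and Reznick \cite{CDLR} treated diagonal forms over $\mathbb C((x,y))$. They used Weierstrass preparation to make the coefficients polynomial up to $d$-th powers, and their argument also covers diagonal forms over $\Frac F\langle T\rangle$. Harbater, Hartmann and Krashen \cite{HHK1,HHK2} and Hu \cite{Hu} computed $u$-invariants of related fields, and Mehmeti \cite{Meh} developed patching on Berkovich curves for homogeneous varieties. These methods do not reach a general hypersurface, whose moduli vary analytically along the curve. We do not treat non-closed ground fields, non-quasi-compact curves, or more than one analytic variable, and statement (2) remains open in small positive characteristic.

Our proof starts from a section of a nearby algebraic family and corrects it by inserting many rational curves. Attaching such curves to remove obstructions is the comb method of Koll\'ar, Miyaoka and Mori \cite{KMM1}, and Gournay \cite{Gou} used an analytic version of it for pseudo-holomorphic maps. What we need is a non-archimedean version whose estimates do not depend on the section.

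\section{Preliminaries}\label{prelim}

The field $F$ is as in Theorem~\ref{main}. We write $\cO$ for its valuation ring and choose $\varpi\in F$ with $0<|\varpi|<1$. Affinoid algebras are strict, and all radii lie in $|F^\times|$. A reduced affinoid algebra $R$ is complete for the supremum norm, and $R^\circ$ denotes its unit ball; see \cite{BGR}. Vectors carry the maximum norm. The closed unit disc with coordinate $T$ is denoted by $\D$.

A smooth projective geometrically connected variety $X$ is \emph{separably rationally connected} (SRC) if, over an algebraic closure, there is a morphism $h\colon\PP^1\to X$ with $h^*T_X$ ample. Such an $h$ is called very free.

A \emph{test pair} $(R,\beta)$ consists of a reduced $F$-affinoid algebra $R$ and a non-zero-divisor $\beta\in\varpi R^\circ$. Every affine $F$-variety $Y$ below comes with a fixed closed embedding into an affine space. A point $x\in Y(R[1/\beta])$ is \emph{$C$-bounded} if its coordinates lie in $\beta^{-C}R^\circ$. We write $x\equiv x'\pmod{\beta^n}$ if the differences of the coordinates lie in $\beta^nR^\circ$.

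Let $\pi\colon Y\to Y'$ be a morphism of affine varieties, and let $C\geqslant0$ be an integer. There is an integer $C'\geqslant1$, independent of the test pair, with the following properties.

\begin{enumerate}
\item \textit{Continuity}. If $x,x'$ are $C$-bounded and $x\equiv x'\pmod{\beta^n}$, then $\pi(x)$ is $C'$-bounded and $\pi(x)\equiv\pi(x')\pmod{\beta^{n-C'}}$.
\item \textit{Newton's lemma}. Suppose that $\pi$ is \'etale and $x$ is $C$-bounded. Let $y\in Y'(R[1/\beta])$ satisfy $y\equiv\pi(x)\pmod{\beta^n}$ with $n\geqslant2C'$. Then $y$ has exactly one lift congruent to $x$ modulo $\beta^{C'}$. This lift is congruent to $x$ modulo $\beta^{n-C'}$.
\item \textit{Bounded lifts}. Suppose that $\pi$ is \'etale and surjective, and that $R=F$. Then every $C$-bounded point of $Y'$ has a $C'$-bounded lift.
\end{enumerate}

Property 1 holds because $\pi$ is given by polynomials and $\varpi^{-1}\in\beta^{-1}R^\circ$. It shows that a change of embedding only changes the constants. For Property 2, present $Y$ in $Y'\times\A^l$ by $l$ equations $P(y,t)=0$ with invertible Jacobian in $t$ \cite[Tag 00U9]{Stacks}. Write $x=(y_0,t_0)$, and let $J$ be the Jacobian at $x$. There is a constant $C''$ such that, for $C''<e\leqslant n-C''$, the map
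\[
h\longmapsto h-\beta^{-e}J^{-1}P(y,t_0+\beta^eh)
\]
is a contraction of $(R^\circ)^l$. This gives existence and uniqueness. Property 3 is proved in Appendix~\ref{app}.

Now let $\delta\in\varpi\cO[y_1,\dots,y_s]$ be nonzero, and put $U=\{\delta\neq0\}\subset\A^s_F$. Let $\cX\subset\PP^N_U$ be a closed subscheme, smooth over $U$ of relative dimension $m$, with SRC fibers. We write $\cX_a$ for the fiber over a field-valued point $a$ of $U$.

The main step is Theorem~\ref{stability} below. Section~\ref{reduction} deduces part (1) of Theorem~\ref{main} from it. Section~\ref{disc} contains its proof: we cut the disc into pieces, solve the problem on each piece, and join the solutions across annuli by Lemma~\ref{interpolation}. Section~\ref{general} passes to arbitrary forms.

\begin{theorem}\label{stability}
There is an integer $c\geqslant2$, depending only on $\cX$ and $\delta$, with the following property. Let $a\in\cO\langle T\rangle^s$ be such that $\beta=\delta(a)\neq0$, and let $a'\in\cO[T]^s$ satisfy $a\equiv a'\pmod{\beta^c}$. If $\cX_{a'}$ has an $F(T)$-point, then $\cX_a$ has a point over $\Frac F\langle T\rangle$.
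\end{theorem}

It is essential that $c$ be chosen before $a'$. A better approximation $a'$ requires a new rational point, over whose complexity we have no control.

\section{Reduction to the case of the disc}\label{reduction}

\begin{lemma}\label{noether}
There is a finite injective homomorphism $F\langle T\rangle\to A$ such that $K$ is separable over $\Frac F\langle T\rangle$.
\end{lemma}

\begin{proof}
Noether normalization gives a finite injective homomorphism, so we may assume $\chr F=p>0$. Then $[K:K^p]=p$. Choose $g\in A\setminus K^p$ of norm less than $1$, and put $T'=T^p+g$. The homomorphisms defined by $T'$ and by $T^p$ have the same reduction, so the first one is also finite \cite[6.3.5]{BGR}. It is injective since $\dim A=1$. Finally, $K=K^p(T')$, which gives separability.
\end{proof}

\begin{lemma}\label{approx}
Let $a\in\cO\langle T\rangle$, let $0\neq\beta\in\cO\langle T\rangle$, and let $c\geqslant1$. There is $a'\in\cO[T]$ with $a-a'\in\beta^c\cO\langle T\rangle$.
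\end{lemma}

\begin{proof}
By Weierstrass preparation, $\beta$ is a unit times $\mu g$, where $0\neq\mu\in\cO$ and $g\in\cO[T]$ is monic. Weierstrass division gives $a=r+g^cq$ with $r\in\cO[T]$ and $q\in\cO\langle T\rangle$. Replace $q$ by a polynomial congruent to it modulo $\mu^c$.
\end{proof}

\begin{lemma}\label{implies}
Theorem~\ref{stability} implies part (1) of Theorem~\ref{main}.
\end{lemma}

\begin{proof}
Let $X$ be a smooth projective SRC variety over $K$. Weil restriction along a finite separable extension preserves this class of varieties, because geometrically it is a product of conjugates. By Lemma~\ref{noether}, we may therefore assume $A=F\langle T\rangle$.

The variety $X$ descends to an SRC variety $X_0$ over a subfield $L\subset K$ generated over $F$ by finitely many elements of $\cO\langle T\rangle$. Among these elements choose a separating transcendence basis $a=(a_1,\dots,a_s)$. Let $Y$ be the Weil restriction of $X_0$ to $F(a)$. Spreading out $Y$, together with a very free curve over a finite extension of $F(a)$, gives a family $\cX\to U$ as in Section~\ref{prelim} with $\cX_a=Y_K$. We have $\delta(a)\neq0$ because the $a_i$ are algebraically independent.

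Take $c$ from Theorem~\ref{stability} and $a'$ from Lemma~\ref{approx}. Since $c\geqslant2$, the element $\delta(a')$ is a unit multiple of $\delta(a)$. Hence $\cX_{a'}$ is a smooth projective SRC variety over $F(T)$. Every such variety has an $F(T)$-point \cite{GHS,dJS}. Theorem~\ref{stability} now gives a point of $Y(K)=X_0(L\otimes_{F(a)}K)$. Multiplication $L\otimes_{F(a)}K\to K$ sends it to a point of $X(K)$.
\end{proof}

\section{The case of the disc}\label{disc}

We may assume $m\geqslant1$. Cover $\cX$ by finitely many affine open sets $W_i=\cX\cap\{G_i\neq0\}$, where the $G_i\in\cO[y][X_0,\dots,X_N]$ are forms of the same degree $e$. The coordinates on $W_i$ are $y$, $1/\delta$, and the ratios $X^\nu/G_i$ with $|\nu|=e$. We take the $W_i$ so small that there are maps $\phi_i\colon W_i\to\A^m$ for which $(y,\phi_i)\colon W_i\to U\times\A^m$ is \'etale.

Lemma~\ref{curves} gives affine \'etale covers $M_i\to W_i$ and $U$-morphisms
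\[
h_{il}\colon M_i\times\PP^1\to\cX,\qquad 1\leqslant l\leqslant m.
\]
At $\tau=0$, where $\tau$ is the coordinate on $\PP^1$, each $h_{il}$ is the map $M_i\to W_i$, and the derivatives in $\tau$ form a basis of the relative tangent space.

In this section a \emph{constant} is a positive integer depending only on these data, and \emph{bounded} means $C$-bounded for a constant $C$. Let $a,a',\beta$ be as in Theorem~\ref{stability}, and fix $\sigma\in\cX_{a'}(F(T))$. We will require $c$ to exceed finitely many constants, none of which depends on $c$.

Given pairwise disjoint closed annuli in $\D$, we call the connected components of the complement of the corresponding open annuli the \emph{pieces}. Each annulus $\cA$ meets an inner and an outer piece, in its two boundary circles. For a piece $V$, let $V^+$ be the union of $V$ and the adjacent annuli. Both $V$ and $V^+$ are connected affinoids.

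\begin{lemma}\label{cutting}
There is a finite set of pairwise disjoint closed annuli in $\D$ such that:
\begin{enumerate}
\item Each annulus is $\{\lambda^{-1}\leqslant|z|\leqslant\lambda\}$ for some affine coordinate $z$ and some $\lambda>1$. On it $\beta$ is invertible and $\|\beta\|\leqslant\eta^{1/2}$, where $\eta<1$ is the value of $|\beta|$ on the circle $|z|=1$.
\item For each piece $V$ there is an index $i$ such that $\sigma$ is a bounded point of $W_i$ for the test pair $(\cO(V^+),\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Nullstellensatz there is a constant $C$ with
\[
\max_i|G_i|\geqslant|\delta|^C\max_l|X_l|^e
\]
at every $F$-point of $\cX$ with $|y|\leqslant1$. Write $\sigma$ in polynomial homogeneous coordinates, and let $P_i\in F[T]$ be the polynomials $G_i(\sigma)$ divided by their greatest common divisor. Recall that $|\delta(a')|=|\beta|$ on $\D$. So (2) holds as soon as $|P_i|>|\varpi|\max_j|P_j|$ on $V^+$. Indeed, the meromorphic functions $\beta^{C+1}(X^\nu/G_i)(\sigma)$ are then bounded by $1$ on $V^+$, and hence have no poles there.

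Let $\Sigma$ be the finite subtree of the Berkovich disc spanned by the Gauss point and the zeros of $\beta$ and of the nonzero $P_i$. The functions $|\beta|$ and $|P_i|$ are continuous and factor through the retraction onto $\Sigma$. The inequalities $|P_i|>|\varpi|\max_j|P_j|$ define an open cover of $\Sigma$. Choose short disjoint segments in the interiors of the edges, such that each component of their complement, together with its adjacent segments, lies in one member of this cover. Their preimages are the required annuli. Shortening the segments gives the inequality in (1).
\end{proof}

Fix these annuli, and an index $i$ for each piece.

\begin{lemma}\label{chart}
There are constants $C_0,C_1$ such that, if $c\geqslant C_1$, every piece $V$ has a $C_1$-bounded point
\[
\psi_V\in W_i\bigl(\cO(V^+)\langle u_1,\dots,u_m\rangle[1/\beta]\bigr)
\]
over $a$ with $\phi_i(\psi_V(u))=\phi_i(\sigma)+\beta^{C_0}u$. For every test pair $(R,\beta)$ over $\cO(V^+)$ it satisfies:
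\begin{enumerate}
\item If $w\in(\beta^nR^\circ)^m$ and $0\leqslant n\leqslant c$, then $\psi_V(w)\equiv\sigma\pmod{\beta^{n-C_1}}$.
\item If $x\in W_i(R[1/\beta])$ lies over $a$ and $x\equiv\sigma\pmod{\beta^n}$ with $n\geqslant C_1$, then $x=\psi_V(w)$ for a unique $w\in(\beta^{n-C_1}R^\circ)^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C'$ be the constant of Properties 1 and 2 for $W_i\to U\times\A^m$, and put $C_0=2C'$. The points $a,a'$ of $U$, with coordinates $y$ and $1/\delta$, are congruent modulo $\beta^{c-2}$. Define $\psi_V$ as the lift of $(a,\phi_i(\sigma)+\beta^{C_0}u)$ given by Newton's lemma. The same lemma gives (1). For (2), put $w=\beta^{-C_0}(\phi_i(x)-\phi_i(\sigma))$, and use Property 1 and the uniqueness of the lift.
\end{proof}

\begin{corollary}\label{transition}
There is a constant $C_2$ with the following property for $c\geqslant2C_2$. Let $\cA$ be an annulus with inner piece $V$ and outer piece $V'$. There are $m$-tuples of power series $\Theta,\Theta'$ in $\cO(\cA)^\circ\langle\beta^{-C_2}w\rangle$ such that, over $\cA$,
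\[
\psi_{V'}(w)=\psi_V(\Theta(w)),\qquad \psi_V(w)=\psi_{V'}(\Theta'(w)),\qquad \Theta(0)\equiv0\pmod{\beta^{c-C_2}}.
\]
\end{corollary}

\begin{proof}
Let $i,i'$ be the indices of $V,V'$. Over $\cA$, the point $\sigma$ is bounded in $W_i\cap W_{i'}$, which is closed in $W_i\times W_{i'}$. Apply Newton's lemma to the open immersion $W_i\cap W_{i'}\to W_{i'}$, and then Property 1. This shows that a point of $W_{i'}$ congruent to $\sigma$ modulo $\beta^n$, with $n$ larger than a constant, lies in $W_i$ and is congruent to $\sigma$ there, with a constant loss in $n$. Now apply Lemma~\ref{chart} to $\psi_{V'}(\beta^{C_2}u)$ and to $\psi_{V'}(0)$. The construction of $\Theta'$ is symmetric.
\end{proof}

For the next two lemmas, fix an annulus $\cA$, with $z,\lambda,\eta$ as in Lemma~\ref{cutting}. Since $\beta$ is invertible on $\cA$, the chart of the inner piece is an analytic map $\psi(z,u)$ from $\cA\times\{|u|\leqslant1\}$ to $\cX$. A \emph{section} means a map to $\cX$ lying over $a$.

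\begin{lemma}\label{teeth}
There is a constant $C_3$ such that, for $c\geqslant C_3$ and $\rho=\eta^{C_3}$, the following holds. For every $\omega\in F$ with $|\omega|=1$ there are analytic maps over $a$,
\[
H_{\omega l}\colon\{|z-\omega|\leqslant\rho\}\times\{|u|\leqslant\rho\}\times\PP^1\to\cX,\qquad 1\leqslant l\leqslant m,
\]
which for $|\tau|\leqslant\rho$ have the form
\[
H_{\omega l}(z,u,\tau)=\psi\bigl(z,u+\tau g_{\omega l}(z,u,\tau)\bigr),\qquad \|g_{\omega l}\|\leqslant1.
\]
The matrix with columns $g_{\omega l}(\omega,0,0)$ has an inverse of norm at most $\rho^{-1}$.
\end{lemma}

\begin{proof}
Put $b=\beta(\omega)$, so that $|b|=\eta$. By Property 3, the point $x=\psi(\omega,0)$ has a bounded lift $\mu\in M_i(F)$. The coordinates of $\psi$ are bounded by $\eta^{-C_1}$ for $|z-\omega|<1$ and $|u|\leqslant1$. Hence $\psi\equiv x\pmod{b^{n-C_1}}$ on the polydisc $|z-\omega|,|u|\leqslant\eta^n$. If $n$ is a large enough constant, Newton's lemma lifts $\psi$ on this polydisc to a bounded map to $M_i$ through $\mu$. Composing with $h_{il}$ defines $H_{\omega l}$.

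The preimage of $W_i$ in $M_i\times\A^1$ contains $\{\tau=0\}$, so it contains a principal open set $\{1+\tau Q\neq0\}$. Enlarge the constant $n$, and take $c\geqslant n$. By Property 1 and Lemma~\ref{chart}(1), the restriction of $H_{\omega l}$ to $|\tau|\leqslant\eta^n$ lies in $W_i$ and is congruent to $\sigma$ modulo $\beta^{C_1}$. By Lemma~\ref{chart}(2), it equals $\psi(z,u+\tau g_{\omega l})$, and $\|g_{\omega l}\|\leqslant\eta^{-n}$.

The matrix in the statement is $b^{-C_0}$ times the value at $\mu$ of the matrix $\bigl(\partial_\tau(\phi_i\circ h_{il})|_{\tau=0}\bigr)_l$. The latter is invertible over $\cO(M_i)$, so its inverse is bounded at $\mu$. It remains to replace $\tau$ by $b^n\tau$ and to take $C_3$ large.
\end{proof}

The next lemma joins two sections at distance $\rho^{12}$, with an arbitrarily small error at the two ends. Let $\Gamma^\pm$ be the circles $|z|=\lambda^{\pm1}$.

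\begin{lemma}\label{interpolation}
Let $k\geqslant1$. To every pair $w^-,w^+\in\cO(\cA)^m$ of norm at most $\rho^{12}$ one can assign a section over $\cA$ whose restrictions to $\Gamma^\pm$ are $\psi(z,w^\pm+E^\pm)$. The errors $E^\pm\in\cO(\Gamma^\pm)^m$ have norm at most $\lambda^{-k}$, and they are $\rho^{-5}\lambda^{-k}$-Lipschitz functions of $(w^-,w^+)$.
\end{lemma}

\begin{proof}
\textit{Step 1. Choice of poles.} Choose units $\omega_1,\dots,\omega_{2k+1}$ with distinct residues. For each pair $j=(q,l)$, with $1\leqslant q\leqslant2k+1$ and $1\leqslant l\leqslant m$, choose $\zeta_j$ with $|\zeta_j-\omega_q|\leqslant\rho^3$. We require that points with the same $q$ be at distance exactly $\rho^3$ from each other. Put $r=\rho^4$. The discs $D_j=\{|z-\zeta_j|\leqslant r\}$ are disjoint; let $\partial D_j=\{|z-\zeta_j|=r\}$. Write $H_j$ and $g_j$ for $H_{\omega_ql}$ and $g_{\omega_ql}$. Each $g_j$ is $\rho^{-1}$-Lipschitz.

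Consider the linear map
\[
L\colon F^{(2k+1)m}\to(F^m)^{2k+1},\qquad L(t)_n=-\sum_jt_j\,g_j(\zeta_j,0,0)\,\zeta_j^{-n-1}\quad(|n|\leqslant k).
\]
Replacing each $\zeta_j$ by $\omega_q$ changes $L$ by an operator of norm at most $\rho^2$. The resulting map is the composite of a block diagonal map, with blocks as in Lemma~\ref{teeth}, and a Vandermonde isometry. Hence $L$ is invertible and
\[
\|L^{-1}\|\leqslant\rho^{-1},
\]
independently of $k$.

\textit{Step 2. Polar parts.} Split a function $f$ on $\partial D_j$ as $f^{\rm reg}+f^{\rm pol}$, according to the nonnegative and negative powers of $z-\zeta_j$. Both parts have norm at most $\|f\|$. The polar part is analytic for $|z-\zeta_j|\geqslant r$. Define coefficients $[f]_n$ by
\[
f^{\rm pol}=\sum_{n\geqslant0}[f]_nz^n\quad(|z|<1),\qquad f^{\rm pol}=-\sum_{n<0}[f]_nz^n\quad(|z|>1).
\]
Then $|[f]_n|\leqslant\|f\|$, and $[1/(z-\zeta_j)]_n=-\zeta_j^{-n-1}$.

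Our unknowns are $t_j\in F$ and $u_j\in\cO(D_j)^m$, in the ball
\[
\|(t,u)\|:=\max_j\max\bigl(|t_j|/r,\|u_j\|\bigr)\leqslant\rho^7.
\]
On $\partial D_j$ put
\[
\tau_j=\frac{t_j}{z-\zeta_j},\qquad S_j(t,u)=\tau_jg_j(z,u_j,\tau_j),\qquad N_j(t,u)=S_j(t,u)-\tau_jg_j(z,0,0).
\]
The map $N_j$ vanishes at the origin and is $\rho^6$-Lipschitz. The map $S_j$ is $1$-Lipschitz in $t$, for the norm $|t|/r$, and $\rho^6$-Lipschitz in $u$. For $|n|\leqslant k$ we have
\[
\sum_j[S_j]_n=L(t)_n+\sum_j[N_j]_n.
\]

\textit{Step 3. The equations.} Write $w^--w^+=\sum_n\gamma_nz^n$, and put
\[
w=w^--\sum_{n\geqslant0}\gamma_nz^n=w^++\sum_{n<0}\gamma_nz^n.
\]
We solve the system
\begin{align}
\sum_j[S_j]_n&=\gamma_n\qquad(|n|\leqslant k),\label{jump}\\
u_j&=w+\sum_{j'\neq j}S_{j'}^{\rm pol}-S_j^{\rm reg}\qquad\text{on }D_j.\label{match}
\end{align}
Given $(t,u)$, put
\[
\tilde t=L^{-1}\Bigl(\gamma_n-\sum_j[N_j(t,u)]_n\Bigr)_{|n|\leqslant k},
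\]
and let $\tilde u_j$ be the right side of \eqref{match} evaluated at $(\tilde t,u)$. Then $|\tilde t|/r\leqslant\rho^{-5}\max(\rho^{12},\rho^{13})=\rho^7$, and so $\|\tilde u_j\|\leqslant\rho^7$. By Step 2, the map $(t,u)\mapsto(\tilde t,\tilde u)$ is $\rho$-Lipschitz. Its fixed point solves \eqref{jump} and \eqref{match}, and is a $\rho^{-5}$-Lipschitz function of $(w^-,w^+)$.

\textit{Step 4. The section.} Put $\Pi=\sum_jS_j^{\rm pol}$. On the complement in $\cA$ of the open discs $|z-\zeta_j|<r$, take the section $\psi(z,w+\Pi)$. On $D_j$, take
\[
H_j\Bigl(z,u_j(z),\frac{t_j}{z-\zeta_j}\Bigr),
\]
where the last argument is a morphism $D_j\to\PP^1$. By \eqref{match}, we have $w+\Pi=u_j+S_j$ on $\partial D_j$. So these sections agree there and glue to a section over $\cA$. Put $\pi_n=\sum_j[S_j]_n$. By \eqref{jump}, the errors are
\[
E^-=\sum_{n>k}(\pi_n-\gamma_n)z^n,\qquad E^+=\sum_{n<-k}(\gamma_n-\pi_n)z^n.
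\]
The coefficients have norm at most $1$ and are $\rho^{-5}$-Lipschitz in $(w^-,w^+)$. Both estimates follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stability}]
Take $c=C_1+2C_2+24C_3$. On every annulus, Corollary~\ref{transition} and Lemma~\ref{cutting} give
\[
\|\Theta(0)\|\leqslant\eta^{(c-C_2)/2}\leqslant\rho^{12}.
\]
From now on the estimates may depend on $a$ and $\sigma$.

Let $\mathcal E$ be the Banach space of collections $(v,w)$, where $v_V\in\cO(V)^m$ for each piece $V$, and $w_{V,\cA}\in\cO(\cA)^m$ for each piece $V$ and each adjacent annulus $\cA$. Consider
\[
\partial\colon\mathcal E\to\prod_{(V,\cA)}\cO(V\cap\cA)^m,\qquad \partial(v,w)=(v_V-w_{V,\cA}).
\]
This map is surjective, by Tate's acyclicity theorem for the cover of $V^+$ by $V$ and the adjacent annuli. By the open mapping theorem there is $\kappa\geqslant1$ such that every element $f$ of the target has a preimage of norm at most $\kappa\|f\|$.

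Fix a small $\varepsilon>0$, independent of $k$, and let $\|(v,w)\|\leqslant\varepsilon$. On an annulus $\cA$ with inner piece $V$ and outer piece $V'$, apply Lemma~\ref{interpolation} to
\[
w^-=w_{V,\cA},\qquad w^+=\Theta(w_{V',\cA}).
\]
For large $k$, both $w^+$ and $w^++E^+$ lie in the domain of $\Theta'$, and $\Theta'(w^+)=w_{V',\cA}$. The boundary values of the resulting section are therefore
\[
\psi_V(w_{V,\cA}+E_{V,\cA})\qquad\text{and}\qquad\psi_{V'}(w_{V',\cA}+E_{V',\cA}),
\]
where $E_{V,\cA}=E^-$ and $E_{V',\cA}=\Theta'(w^++E^+)-\Theta'(w^+)$. The last expression is $E^+$ multiplied by a fixed matrix of convergent power series in $(w^+,E^+)$. Hence the norm and the Lipschitz constant of $E=(E_{V,\cA})$ on the $\varepsilon$-ball tend to zero as $k\to\infty$. Choose $k$ so that they are at most $\varepsilon/\kappa$ and $1/(2\kappa)$, respectively.

Put $x_0=0$. Given $x_n$, choose $x_{n+1}$ with
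\[
\partial x_{n+1}=E(x_n),\qquad\|x_{n+1}-x_n\|\leqslant\kappa\|E(x_n)-\partial x_n\|.
\]
By induction, $\|x_{n+1}-x_n\|\leqslant2^{-n}\varepsilon$. The limit $(v,w)$ lies in the $\varepsilon$-ball and satisfies $\partial(v,w)=E(v,w)$. This equation says that the sections $\psi_V(v_V)$ over the pieces agree with the sections over the annuli.

We obtain a section over $\D\setminus\{\beta=0\}$ that is meromorphic at the zeros of $\beta$. The ratios of its homogeneous coordinates are meromorphic on $\D$. They have finitely many poles, so they belong to $\Frac F\langle T\rangle$.
\end{proof}

By Lemma~\ref{implies}, part (1) of Theorem~\ref{main} is proved.

\section{The general case}\label{general}

To treat singular forms we use the following result.

\begin{theorem}[Hogadi--Xu \cite{HX}]\label{HX}
Let $k$ be a field of characteristic zero, and let $\mathcal Y\to C$ be a dominant projective morphism from a $k$-variety to a smooth curve, with rationally connected generic fiber. Then the fiber over any $k$-point of $C$ contains a geometrically irreducible, rationally connected closed $k$-subvariety.
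\end{theorem}

\begin{corollary}\label{source}
Let $f$ be a form of degree $d\geqslant2$ in $d+1$ variables over a field $k$ of characteristic zero. There is a $k$-morphism from a smooth projective SRC variety to $\{f=0\}\subset\PP^d_k$.
\end{corollary}

\begin{proof}
The generic member of the pencil $f+t\sum X_l^d$ is a smooth Fano hypersurface. It is rationally connected by \cite{Cam,KMM2}. Apply Theorem~\ref{HX} to its closure in $\PP^d\times\A^1$ at $t=0$, and resolve the singularities of the resulting subvariety. In characteristic zero a smooth projective rationally connected variety is SRC.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, parts (2) and (3)]
We may assume that $d\geqslant2$ and that there are exactly $d+1$ variables. Part (2) follows from Corollary~\ref{source} and part (1).

For (3), let $S$ be the affine space over $\mathbb Z$ parametrizing these forms. Let $S'\subset S$ be an integral closed subscheme whose generic point has characteristic zero. Apply Corollary~\ref{source} at that point, and spread out the variety, the morphism, and a very free curve. Over a dense open subset of $S'$ we obtain a smooth projective family with SRC fibers that maps to the universal hypersurface.

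By Noetherian induction, finitely many such locally closed subsets cover $S_{\mathbb Q}$. Their complement is constructible and has no point of characteristic zero, so it lies over finitely many primes. Let $p_0(d)$ bound these primes. If $\chr F>p_0(d)$, then each of our hypersurfaces over $K$ receives a morphism from a smooth projective SRC $K$-variety, and part (1) applies.
\end{proof}

\appendix

\section{Bounded families of rational curves}\label{app}

We keep the notation of Section~\ref{prelim}.

\begin{lemma}\label{curves}
Let $W\subset\cX$ be an affine open subset. There are a surjective \'etale morphism $\pi\colon M\to W$ with $M$ affine, and $U$-morphisms $h_1,\dots,h_m\colon M\times\PP^1\to\cX$, such that $h_l|_{\tau=0}=\pi$ and the vectors $\partial_\tau h_l|_{\tau=0}$ form a basis of $\pi^*T_{\cX/U}$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the $U$-scheme of very free morphisms from $\PP^1$ to the fibers of $\cX$. For such a morphism $h$ we have $H^1(\PP^1,h^*T_{\cX/U}(-2))=0$. Hence the map $\mathcal H\to T_{\cX/U}$ taking $h$ to its $1$-jet at $0$ is smooth, and in particular open.

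Every point of a smooth projective SRC variety over an algebraically closed field lies on a very free curve \cite[Theorem IV.3.9]{Kol}. So the image of $\mathcal H$ meets each tangent space in a nonempty open set, which contains a basis. It follows that the scheme of $m$-tuples of very free curves, with a common value and independent derivatives at $0$, is smooth and surjective over $\cX$. It therefore has a section over an affine \'etale cover of $W$.
\end{proof}

\begin{proof}[Proof of Property 3]
Suppose that no $C'$ works. For each $n$, choose a nonzero $\beta_n\in\varpi\cO$ and a point $y_n\in Y'(F)$ that is $C$-bounded with respect to $\beta_n$ but has no $n$-bounded lift. Pass to a nonprincipal ultrapower $F^*$, with valuation ring $\cO^*$, and let $\beta$ and $y$ be the classes of these sequences.

The ring $V=\cO^*[1/\beta]$ contains $F$, and $y\in Y'(V)$. It is a valuation ring of the algebraically closed field $F^*$, so it is strictly henselian. Since $\pi$ is \'etale and surjective, $y$ lifts to $Y(V)$. The finitely many coordinates of the lift lie in $\beta^{-C'}\cO^*$ for some integer $C'$. Hence $y_n$ has a $C'$-bounded lift for infinitely many $n$, a contradiction.
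\end{proof}

\begin{thebibliography}{99}

\bibitem{BGR} S.~Bosch, U.~G\"untzer, R.~Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.

\bibitem{Cam} F.~Campana, Connexit\'e rationnelle des vari\'et\'es de Fano, \emph{Ann. Sci. \'Ecole Norm. Sup.} 25 (1992), 539--545.

\bibitem{CDLR} M.~D.~Choi, Z.~D.~Dai, T.~Y.~Lam, B.~Reznick, The Pythagoras number of some affine algebras and local algebras, \emph{J. Reine Angew. Math.} 336 (1982), 45--82.

\bibitem{dJS} A.~J.~de Jong, J.~Starr, Every rationally connected variety over the function field of a curve has a rational point, \emph{Amer. J. Math.} 125 (2003), 567--580.

\bibitem{Gou} A.~Gournay, A Runge approximation theorem for pseudo-holomorphic maps, \emph{Geom. Funct. Anal.} 22 (2012), 311--351.

\bibitem{GHS} T.~Graber, J.~Harris, J.~Starr, Families of rationally connected varieties, \emph{J. Amer. Math. Soc.} 16 (2003), 57--67.

\bibitem{HHK1} D.~Harbater, J.~Hartmann, D.~Krashen, Applications of patching to quadratic forms and central simple algebras, \emph{Invent. Math.} 178 (2009), 231--263.

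\bibitem{HHK2} D.~Harbater, J.~Hartmann, D.~Krashen, Weierstrass preparation and algebraic invariants, \emph{Math. Ann.} 356 (2013), 1405--1424.

\bibitem{HX} A.~Hogadi, C.~Xu, Degenerations of rationally connected varieties, \emph{Trans. Amer. Math. Soc.} 361 (2009), 3931--3949.

\bibitem{Hu} Y.~Hu, The Pythagoras number and the $u$-invariant of Laurent series fields in several variables, \emph{J. Algebra} 426 (2015), 243--258.

\bibitem{Kol} J.~Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem{KMM1} J.~Koll\'ar, Y.~Miyaoka, S.~Mori, Rationally connected varieties, \emph{J. Algebraic Geom.} 1 (1992), 429--448.

\bibitem{KMM2} J.~Koll\'ar, Y.~Miyaoka, S.~Mori, Rational connectedness and boundedness of Fano manifolds, \emph{J. Differential Geom.} 36 (1992), 765--779.

\bibitem{Lang} S.~Lang, On quasi algebraic closure, \emph{Ann. of Math.} 55 (1952), 373--390.

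\bibitem{Meh} V.~Mehmeti, Patching over Berkovich curves and quadratic forms, \emph{Compos. Math.} 155 (2019), 2399--2438.

\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
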